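# A Wegner estimate and a bounded density of states for the Poisson Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Wegner estimate, linear in the volume and in the length of the energy interval, for Schrödinger operators with a pure Poisson potential in every dimension $d\ge2$. For a class of single-site potentials that includes every $C^1$, compactly supported, radially nonincreasing bump, it holds at all energies and all intensities. Hence the density of states exists and is locally bounded. The proof moves a whole cluster of particles and, like Bouleau's lent particle method, differentiates in their positions.

## 1. The problem and the result

Let $\omega$ be a Poisson process of intensity $\lambda>0$ on $\mathbb R^d$. Let $u$ be a real Lipschitz function supported in $B_r=B(0,r)$. The Poisson Hamiltonian is
$$H_\omega=-\Delta+V_\omega,\qquad V_\omega=\sum_{x\in\omega}u(\cdot-x).$$
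Let $H_L$ be its restriction to $\Lambda=(0,L)^d$ with Dirichlet or Neumann conditions. The integrated density of states $\mathcal N$ is the nondecreasing function given at its continuity points by the Dirichlet limit [PF]
$$\mathcal N(E)=\lim_{L\to\infty}L^{-d}\,\mathbb E\operatorname{Tr}\mathbf 1_{(-\infty,E]}(H_L).$$

It is a long-standing problem to prove a Wegner estimate for this model and to show that $\mathcal N$ has a locally bounded density (see [LMW, GHK] for background). The obstacle is that the only continuous random variables are the positions, and moving a particle changes $V_\omega$ by a function of mean zero.

### Best previous results

The literature is quoted from memory. None of the following results is used in the proofs.

* Wegner estimates are known when the particles carry additional random couplings with a density [CH]. For alloy-type models the optimal estimate is in [CHK].
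* For the pure Poisson model, Germinet, Hislop and Klein [GHK] proved localization at low energy without an a priori Wegner estimate, using the method of Bourgain and Kenig [BK]. That method gives a logarithmic modulus of continuity for $\mathcal N$ in the localized region [GK].
* Bourgain and Klein [BKl] proved a logarithmic modulus at all energies for bounded potentials in $d\le3$.
* Tip [T] proved absolute continuity of $\mathcal N$ for a special class of repulsive potentials, as I recall by a dilation argument. The natural monotonicity condition for dilations, $2u+y\cdot\nabla u\le0$, fails for every bounded nonzero $u\ge0$.

To my knowledge, for $d\geq 2$ not even Hölder continuity of $\mathcal N$ was known for any bounded, compactly supported $u\neq0$.

### The new result

We assume monotonicity only at the outer edge of the support.

> **(E)** For each unit vector $\theta$ there are a half-space $S=\{y\cdot\theta>t\}$ and a vector $v$ such that $-v\cdot\nabla u\ge0$ a.e. in $S$, and $-v\cdot\nabla u\ge1$ a.e. in some ball contained in $S$.

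Every nonzero, radially nonincreasing $u\in C^1_c$ satisfies (E): take $t=0$ and $v$ a large multiple of $\theta$. So does any Lipschitz function that agrees with such a bump outside a ball strictly smaller than the bump's support and concentric with it. Thus every compactly supported Lipschitz function satisfies (E) after an arbitrarily small smooth perturbation.

**Theorem.** *Let $d\ge2$ and $\lambda>0$. Let $u$ be Lipschitz, compactly supported, and satisfy (E). Let $J$ be a compact interval, and assume one of the following:*

*(a) $\int u>0$;*

*(b) $J\subset(-\infty,-E_*]$, where $E_*=E_*(u)$ is defined in Section 2.*

*Then there are $C,c>0$ such that, for all $L\ge1$ and all intervals $I\subset J$,*
$$\mathbb E\operatorname{Tr}\mathbf 1_I(H_L)\le C\,|I|\,L^d+Ce^{-cL^d}.\tag{1}$$
*In particular, if $\int u>0$, then $\mathcal N$ is locally Lipschitz on $\mathbb R$. Whatever the sign of $\int u$, it is locally Lipschitz on $(-\infty,-E_*)$.*

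The last term in (1) cannot be dropped in general. With probability at least $e^{-\lambda(L+2r)^d}$ the potential vanishes on $\Lambda$, so the free eigenvalues are atoms. I make no claim for discontinuous $u$, for $u$ violating (E), or for energies above $-E_*$ when $\int u\le0$.

### Method

Bouleau [B] studies a Poisson functional by adding a particle, differentiating in its position, and taking it back with the Mecke formula. For an eigenvalue with eigenfunction $\psi$, the derivative is $-\int\nabla u(y-x)\psi(y)^2dy$, which has no sign.

We vary the positions in a cluster instead. Some of its particles form a moving shell. The others form a barrier that hides the negative part of the derivative of the potential. All eigenvalues in $J$ then move in the same direction (Section 2), which permits spectral averaging (Section 3). A unique continuation estimate (Section 4) shows that every eigenfunction feels such clusters, at a cost with finite moments.

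Vector fields in position space were used for Wegner estimates in displacement models in [KLNS]. The use of quantitative unique continuation in this subject goes back to [BK].

All functions below are real. We use freely that solutions of $\Delta\psi=U\psi$ with $U$ locally bounded are continuous, lie in $H^2_{\rm loc}$, and satisfy Caccioppoli's inequality.

## 2. The cluster

**Lemma 1.** *There are $\delta\in(0,1)$, $\rho\ge2r+4$, points $a_1,\dots,a_n$ with $\big||a_j|-\rho\big|\le r$, and vectors $v_1,\dots,v_n$ with the following property. Whenever $|x_j-a_j|<\delta$ for all $j$, the function*
$$D=-\sum_{j\le n}v_j\cdot\nabla u(\cdot-x_j)$$
*satisfies $D\ge1$ a.e. on $B_\rho\setminus B_{\rho-2\delta}$ and $D\ge0$ a.e. outside $B_\rho$.*

*Proof.* By (E), for each $\theta$ there are $y_\theta\in B_r$, $v_\theta$ and $\delta\in(0,1)$ such that $g_\theta=-v_\theta\cdot\nabla u(y_\theta+\cdot)$ satisfies
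$$g_\theta\ge1\ \text{ on }B_{6\delta},\qquad g_\theta\ge0\ \text{ on }\{w\cdot\theta>-6\delta\}.$$
Since $g_\theta$ vanishes outside $B_{2r}$, the same $y_\theta,v_\theta$ work for all nearby directions after halving $\delta$. By compactness, one $\delta$ works for all $\theta$.

Take $\rho\ge\max(2r+4,r^2/\delta)$. If $|w|\le2r$ and $w\cdot\theta\le-6\delta$, then
$$|\rho\theta+w|^2\le\rho^2-12\rho\delta+4r^2\le(\rho-3\delta)^2 .$$
For $x=\rho\theta-y_\theta+z$ with $|z|<\delta$, we have $-v_\theta\cdot\nabla u(y-x)=g_\theta(y-\rho\theta-z)$. This function is therefore nonnegative outside $B_{\rho-2\delta}$, and it is at least $1$ on $B(\rho\theta,5\delta)$.

Choose $\theta_1,\dots,\theta_n$ so that these balls cover $B_\rho\setminus B_{\rho-2\delta}$. Put $a_j=\rho\theta_j-y_{\theta_j}$ and $v_j=v_{\theta_j}$. ∎

Set
$$D_0=\operatorname{Lip}(u)\sum_j|v_j|,\qquad M=\frac{D_0+1}{\delta^2},\qquad E_*=M+n\|u\|_\infty,$$
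and let $\rho_*=\rho+2r+2$ and $B_*=B_{\rho_*}$. Then $|D|\le D_0$, and the potentials of the $n$ shell particles are supported in $B_{\rho_*-1}\setminus B_2$.

Next we add the barrier. There are $N\ge n$ and disjoint open balls $O_1,\dots,O_N$, with $O_j\subset B(a_j,\delta)$ for $j\le n$, such that
$$\sum_{j\le N}u(y-x_j)-E\ge M\qquad\Big(y\in B_\rho,\ E\in J,\ \mathbf x\in\mathcal O:=\prod_{j\le N}O_j\Big).\tag{2}$$
In case (b), take $N=n$. In case (a), $\varepsilon^d\sum_{a\in\varepsilon\mathbb Z^d}u(y-a)\to\int u>0$ uniformly in $y$. So for small $\varepsilon$, the extra points $\varepsilon\mathbb Z^d\cap B_{\rho+r}$ give (2) with room to spare, and the inequality survives small displacements. In both cases we can then choose small disjoint balls.

Fix a half-open cube $\square$, centred at $0$, containing $B_{\rho_*+r}$ and all the $O_j$.

Until the end of Section 3, $\Lambda$ is any cube containing $\square$, and $\omega'$ is any locally finite configuration with no point in $\square$. Write $H(\mathbf x)=-\Delta+V$ for the operator on $\Lambda$ with configuration $\omega'+\sum_{j\le N}\delta_{x_j}$. Only the cluster particles contribute to $V$ on $B_*$, so $|V|\le N\|u\|_\infty$ there. **All constants are independent of $\Lambda$ and $\omega'$.**

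Fix $\zeta\in C_c^\infty(B_\rho)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\rho-2\delta}$, and $|\nabla\zeta|\le1/\delta$.

**Lemma 2.** *Let $\mathbf x\in\mathcal O$ and $E\in J$.*

*(i) For every $f\in H^2_{\rm loc}(B_*)$,*
$$\int_{B_2}f^2\le\int Df^2+\delta^2\int\zeta^2f\,(-\Delta+V-E)f .$$

*(ii) Suppose $\psi_1,\dots,\psi_m$ solve $\Delta\psi=(V-E)\psi$ in $B_2$, and $\int_{B_2}(\sum\alpha_i\psi_i)^2\le\Theta|\alpha|^2$ for all $\alpha\in\mathbb R^m$. Then $\sum_i\int_{B_1}\psi_i^2\le\Theta$.*

*Proof.* (i) Write $B^-=B_{\rho-2\delta}$. Integration by parts and (2) give
$$\int\zeta^2f(-\Delta+V-E)f=\int|\nabla(\zeta f)|^2+(V-E)\zeta^2f^2-|\nabla\zeta|^2f^2\ \ge\ M\int_{B^-}f^2-\delta^{-2}\int_{B_\rho\setminus B^-}f^2 .$$
Lemma 1 gives $\int Df^2\ge\int_{B_\rho\setminus B^-}f^2-D_0\int_{B^-}f^2$. Multiply the first inequality by $\delta^2$ and add the second. The claim follows from $M\delta^2-D_0=1$ and $B_2\subset B^-$.

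(ii) For $f=\sum\alpha_i\psi_i$ we have $\Delta f^2=2|\nabla f|^2+2(V-E)f^2\ge0$ in $B_2$. Hence $|B_1|f(y)^2\le\Theta|\alpha|^2$ for $y\in B_1$. Taking $\alpha_i=\psi_i(y)$ gives $|B_1|\sum_i\psi_i(y)^2\le\Theta$. Integrate over $B_1$. ∎

## 3. Averaging over the cluster particles

The potential depends nonlinearly on the positions, so the usual spectral averaging lemma does not apply. We prove a substitute with a small error term.

**Proposition 3.** *For $0<\eta<1$ and every interval $I\subset J$,*
$$\frac1{|\mathcal O|}\int_{\mathcal O}\operatorname{Tr}\big[(\mathbf 1_{B_1}-\eta\mathbf 1_{B_*})\,\mathbf 1_I(H(\mathbf x))\big]\,d\mathbf x\le C\eta^{-2}|I| .$$

*Proof.* Let $\mathbf v=(v_1,\dots,v_n,0,\dots,0)\neq0$. Since $\mathcal O$ is open, bounded and convex, $T=\{t:\mathbf x+t\mathbf v\in\mathcal O\}$ is an open interval of uniformly bounded length. Write $H_t,V_t,D_t$ for the objects at $\mathbf x+t\mathbf v$. By Fubini's theorem it suffices to prove
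$$\int_T\operatorname{Tr}\big[(\mathbf 1_{B_1}-\eta\mathbf 1_{B_*})\mathbf 1_I(H_t)\big]dt\le C\eta^{-2}|I|.\tag{3}$$

Put
$$q_t(f,g)=\int D_tfg=\sum_{j\le n}\int u(\cdot-x_j-tv_j)\,v_j\cdot\nabla(fg).$$
Then $\|V_t-V_s\|_\infty\le D_0|t-s|$, and
$$\int(V_t-V_s)fg=\int_s^tq_\tau(f,g)\,d\tau,\qquad|q_t(f,g)-q_s(f,g)|\le C|t-s|\,\|f\|_{H^1}\|g\|_{H^1},\tag{4}$$
where the norms are taken over $B_{\rho_*-1}$.

**Step 1: eigenvalue velocities.** The ordered eigenvalues $E_k(t)$ are Lipschitz, so all of them are differentiable on a set $T'\subset T$ of full measure. Let $t\in T'$ and $E=E_k(t)\in J$, and let $P_k(t)$ be the projection onto the whole eigenspace of $E$. We claim
$$\operatorname{Tr}[\mathbf 1_{B_1}P_k(t)]\le E_k'(t).\tag{5}$$

All $E_l$ with $E_l(t)=E$ have the same derivative at $t$, because they are ordered. Choose corresponding orthonormal eigenfunctions $\psi_l(s)$ of $H_s$. They are bounded in $H^1(\Lambda)$, so along a sequence $s\to t$ they converge in $L^2$ to an orthonormal basis $(\psi_l)$ of the eigenspace. For $f$ in that eigenspace,
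$$(E_l(s)-E)\langle f,\psi_l(s)\rangle=\int(V_s-V_t)f\psi_l(s).$$
Divide by $s-t$ and use (4). In the limit, $q_t(f,\psi_l)=E_k'(t)\langle f,\psi_l\rangle$, so $q_t(f,f)=E_k'(t)\|f\|^2$. Lemma 2(i) gives $\int_{B_2}f^2\le E_k'(t)\|f\|^2$, and Lemma 2(ii) gives (5).

**Step 2: counting crossings.** Fix $E\in J$. Call $t\in T$ *visible* if $H_t\psi=E\psi$ for some $\psi$ with $\int_{B_1}\psi^2>\eta\int_{B_*}\psi^2$. We claim there are at most $C\eta^{-2}$ visible times.

Let $t_1,\dots,t_m$ be distinct visible times in an interval of length $\tau$. Normalize the corresponding eigenfunctions by $\int_{B_*}\psi_i^2=1$. By Caccioppoli's inequality they are bounded in $H^1(B_{\rho_*-1})$.

For $i\ne j$, self-adjointness gives $\int(V_{t_i}-V_{t_j})\psi_i\psi_j=0$. By (4), $q_s(\psi_i,\psi_j)$ vanishes for some $s$ between $t_i$ and $t_j$. Hence
$$|q_{t_1}(\psi_i,\psi_j)|\le C\tau\quad(i\ne j),\qquad\text{while}\qquad|q_{t_1}(\psi_i,\psi_i)|\le D_0 .$$
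For $f=\sum\alpha_i\psi_i$ we have $(H_{t_1}-E)f=\sum\alpha_i(V_{t_1}-V_{t_i})\psi_i$. Lemma 2(i) at time $t_1$ therefore gives
$$\int_{B_2}f^2\le D_0|\alpha|^2+C_1\tau\Big(\sum|\alpha_i|\Big)^2\le(D_0+C_1\tau m)|\alpha|^2 .$$
On $B_2$ the potential does not depend on $t$, so Lemma 2(ii) applies and yields $m\eta\le D_0+C_1\tau m$. For $\tau=\eta/(2C_1)$ we get $m\le2D_0/\eta$. Since $T$ is covered by $C/\eta$ such intervals, the claim follows.

**Step 3.** Let $T_k$ be the measurable set of $t\in T'$ such that

* $E_k(t)\in I$;
* $k$ is the smallest index of this eigenvalue;
* $\operatorname{Tr}[(\mathbf 1_{B_1}-\eta\mathbf 1_{B_*})P_k(t)]>0$.

By (5) and the area formula for Lipschitz functions, the left side of (3) is at most
$$\sum_k\int_{T_k}E_k'(t)\,dt=\int_I\sum_k\#\{t\in T_k:E_k(t)=E\}\,dE .$$
For fixed $E$, the sets being counted are disjoint and consist of visible times. Step 2 gives (3). ∎

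## 4. Unique continuation for potentials bounded on average

The nearest cluster is farther than $R$ with probability about $e^{-cR^d}$, so we need unique continuation at cost $e^{o(R^d)}$. Poisson potentials have high peaks, and bounds in terms of the supremum norm are too weak in low dimensions. We use an averaged bound instead.

For locally Lipschitz $U$, put $U^*(x)=\operatorname{ess\,sup}_{B(x,1)}(|U|+|\nabla U|)$.

**Proposition 4.** *Let $d\ge2$. There is $\sigma>0$, and for each $K$ there is $R_0$, such that the following holds for $R\ge R_0$. If $\int_{B_{2R}}U^*\le KR^d$ and $\Delta\psi=U\psi$ in $B_{2R}$, then*
$$\int_{B_{R/10}}\psi^2\le e^{R^{d-\sigma}}\int_{B_1}\psi^2+e^{-R}\int_{B_R}\psi^2 .$$

We first prove a Carleman inequality by Hörmander's commutator method. Keeping a Lipschitz potential in the symmetric part is a device used in [Ba]. Adapting the weight to the coefficients is in the spirit of [KT].

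**Lemma 5.** *Let $\varphi$ be smooth and $W$ Lipschitz on an open subset $\Omega$ of a $d$-dimensional Riemannian manifold. Put $G=|\nabla\varphi|$, $\nu=\nabla\varphi/G$ and $\mu=\Delta\varphi$. Assume $\mu>0$ and:*

1. *$\nabla^2\varphi(\xi,\xi)+\nabla^2\varphi(\nu,\nu)=\mu$ for all unit vectors $\xi\perp\nu$;*
2. *$|\nabla^2\varphi|+|\nabla^3\varphi|\le K_0\mu$ and $\mu\le K_0G$;*
3. *$G\ge1/\varepsilon$, $\ |W|\le\varepsilon G^2$, and $|\nabla W|\le\varepsilon\mu G$ a.e.*

*If $\varepsilon\le\varepsilon_0(d,K_0)$, then every compactly supported $f\in H^2(\Omega)$ satisfies*
$$\int\mu G^2e^{2\varphi}f^2\le\int e^{2\varphi}|(\Delta-W)f|^2 .$$

*Proof.* Here $C$ depends only on $d$ and $K_0$. By density we may assume $g=e^\varphi f\in C_c^\infty$. Then $e^\varphi(\Delta-W)f=\mathsf Sg+\mathsf Ag$, where
$$\mathsf S=\Delta+G^2-W,\qquad\mathsf A=-2\nabla\varphi\cdot\nabla-\mu .$$
Put $\kappa=\nabla^2\varphi(\nu,\nu)-\mu/2$. By hypothesis 2, $|\kappa|+|\nabla\kappa|+|\nabla\mu|\le C\mu$. Integration by parts gives
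$$2\langle\mathsf Sg,\mathsf Ag\rangle=\int4\nabla^2\varphi(\nabla g,\nabla g)+4\nabla^2\varphi(\nu,\nu)G^2g^2+2g\nabla\mu\cdot\nabla g-2(\nabla\varphi\cdot\nabla W)g^2,$$
$$-4\langle\mathsf Sg,\kappa g\rangle=\int4\kappa|\nabla g|^2+4g\nabla\kappa\cdot\nabla g-4\kappa(G^2-W)g^2 .$$
By hypothesis 1, the form $\nabla^2\varphi(\xi,\xi)+\kappa|\xi|^2$ equals $\frac\mu2|\xi|^2$ on $\nu^\perp$. For arbitrary $\xi$ it is therefore at least $\frac\mu4|\xi|^2-C\mu(\xi\cdot\nu)^2$.

Add the two identities. Use hypothesis 3 and $C|g||\nabla g|\le|\nabla g|^2+C'g^2$ to obtain
$$2\langle\mathsf Sg,\mathsf Ag\rangle-4\langle\mathsf Sg,\kappa g\rangle\ge(2-C\varepsilon)\int\mu G^2g^2-C\int\mu(\nu\cdot\nabla g)^2 .$$
Since $2G\,\nu\cdot\nabla g=-\mathsf Ag-\mu g$ and $\mu\le K_0\varepsilon G^2$, we have
$$\int\mu(\nu\cdot\nabla g)^2\le C\varepsilon\|\mathsf Ag\|^2+C\varepsilon\int\mu G^2g^2,\qquad4|\langle\mathsf Sg,\kappa g\rangle|\le\|\mathsf Sg\|^2+C\varepsilon\int\mu G^2g^2 .$$
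Thus
$$\|\mathsf Sg\|^2+2\langle\mathsf Sg,\mathsf Ag\rangle+C\varepsilon\|\mathsf Ag\|^2\ge(2-C\varepsilon)\int\mu G^2g^2.$$
Take $C\varepsilon\le1$. ∎

*Proof of Proposition 4.* Throughout, $R$ is large in terms of $d$ and $K$.

**Step 1: passing to a cylinder.** Give $\mathbb R\times\{\vartheta\in\mathbb R^d:|\vartheta|=R\}$ the product metric. Put
$$\ell=R\log(4R),\qquad\Omega=\{-\ell<s<0\},\qquad X(s,\vartheta)=e^{s/R}\vartheta .$$
The map $X$ sends $\Omega$ conformally onto $\{1/4<|x|<R\}$, with factor $e^{s/R}\le1$. For any function $w$, the polar form of the Laplacian gives
$$(\Delta_{\rm cyl}-W)\big(e^{(d-2)s/(2R)}\,w\circ X\big)=e^{(d+2)s/(2R)}\,(\Delta w-Uw)\circ X,\tag{6}$$
where $W=W_0+(d-2)^2/(4R^2)$ and $W_0=e^{2s/R}\,U\circ X$.

Define a density $m$, equal to zero unless $-\ell<s<0$, by
$$m(s,\vartheta)=e^{2s/R}U^*(X(s,\vartheta))\quad(d=2),\qquad m(s)=e^{s/R}\int_{||x|-Re^{s/R}|<2}U^*(x)\,dx\quad(d\ge3).$$
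We regard $m$ as a function on the cylinder if $d=2$, and on the line if $d\ge3$. Let $\bar m$ be its integral over the unit ball around a point of that space. Then
$$\int m\le4KR^d,\qquad|W_0|+|\nabla W_0|\le C\bar m\quad\text{a.e. on }\Omega.\tag{7}$$
The first bound follows from a change of variables and Fubini. The second holds because $X$ is 1-Lipschitz on $\Omega$ and, for a.e. $x$, we have $U^*\ge(|U|+|\nabla U|)(x)$ throughout $B(x,1)$.

**Step 2: the weight.** We take
$$\varphi=\varphi_0+\varphi_1,\qquad\varphi_0=k\Big(-s+\frac{s^2}\ell\Big),\qquad\varphi_1=\frac{\log R}{k}\,\Phi*m,$$
with $k$ and $\Phi$ specified below. On $\Omega$ we have $-\varphi_0'\ge k$, $\varphi_0''=2k/\ell$ and $0\le\varphi_0\le2k\ell$.

We shall find a function $h\ge c\,k^{-1}(\log R)\,\bar m$ such that, on $\Omega$,
$$G\ge\tfrac12(k+h),\qquad\mu\ge\tfrac12\Big(\frac k\ell+h\Big),\qquad|\nabla^2\varphi|+|\nabla^3\varphi|\le C\Big(\frac k\ell+h\Big),\qquad|\varphi_1|\le\frac{kR}{100},\tag{8}$$
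with $c,C$ depending only on $d$. Write $\langle p\rangle=(1+|p|^2)^{1/2}$.

*Case $d\ge3$.* Take $k=R^{d/2+1/4}$, $\Phi(s)=\langle s\rangle-2s$ and $h=\varphi_1''$. We have
$$\Phi''=\langle s\rangle^{-3}\le1\le-\Phi',\qquad|\Phi'''|\le3\Phi''.$$
This gives the lower bound on $h$ and the first three bounds in (8). The last follows from $|\varphi_1|\le CK\ell R^d(\log R)/k=o(kR)$.

*Case $d=2$.* The cylinder is the flat group $\mathbb R\times(\mathbb R/2\pi R\mathbb Z)$. For $p=(s,p_2)\in\mathbb R^2$, the function $\Psi_0=\langle p\rangle-2s$ satisfies
$$-\partial_s\Psi_0\ge1,\qquad\Delta\Psi_0\ge\langle p\rangle^{-1},\qquad|\nabla^j\Psi_0|\le C\langle p\rangle^{1-j}\quad(0\le j\le3).$$
Also $|\nabla^j\langle p\rangle^{-\gamma}|\le C\gamma\langle p\rangle^{-\gamma-j}$ for $1\le j\le3$ and $0<\gamma<1$. By the product rule we can fix an absolute constant $\gamma\in(0,1/2)$ such that $\Psi=\langle p\rangle^{-\gamma}\Psi_0$ satisfies
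$$-\partial_s\Psi\ge\tfrac12\langle p\rangle^{-\gamma},\qquad\Delta\Psi\ge\tfrac12\langle p\rangle^{-1-\gamma},\qquad|\nabla^j\Psi|\le C\langle p\rangle^{1-\gamma-j}\quad(0\le j\le3).\tag{9}$$

Let $\Phi(p)=\chi_0(p/R)\Psi(p)$, where $\chi_0\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Its support embeds in the cylinder. Take
$$k=R^{1-\gamma/3},\qquad h=\frac{\log R}k\,\big(\mathbf 1_{|p|<R/2}\langle p\rangle^{-1-\gamma}\big)*m .$$
The required lower bound on $h$ is immediate.

Split each convolution $(\nabla^j\Phi)*m$ at $|p|=R/2$. By (9), the part $|p|<R/2$ contributes at least $h/2$ to both $-\partial_s\varphi_1$ and $\Delta\varphi_1$. It contributes at most $Ch$ to the second and third derivatives.

By (7), the part $|p|\ge R/2$ contributes to $\nabla^j\varphi_1$ at most
$$CK\frac{\log R}k\,R^{3-\gamma-j}=CK\,kR^{1-j}\,R^{-\gamma/3}\log R .$$
This is $o(k)$ for $j=1$ and $o(k/\ell)$ for $j=2,3$. The same expression with $j=0$ bounds all of $|\varphi_1|$, and is $o(kR)$. This proves (8).

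**Step 3: checking the hypotheses of Lemma 5.** Hypothesis 1 is the trace identity when $d=2$. When $d\ge3$ it holds because $\varphi$ depends only on $s$. Hypothesis 2 follows from (8), with $K_0=K_0(d)$. Finally, (8) gives
$$G\ge k/2,\qquad\min(G^2,\mu G)\ge kh/4\ge c'(\log R)\,\bar m .$$
By (7), hypothesis 3 therefore holds with $\varepsilon=\varepsilon_0$ for large $R$. Also $\mu G^2\ge k^3/(8\ell)\ge1$.

**Step 4: cutting off.** Let $\chi$ be smooth, supported in $\{1/3\le|x|\le2R/3\}$ and equal to $1$ on $\{1/2\le|x|\le R/2\}$, with two derivatives bounded uniformly in $R$. Apply Lemma 5 and (6) with $w=\chi\psi$.

The function $\Delta w-Uw=2\nabla\chi\cdot\nabla\psi+\psi\Delta\chi$ is supported where $|x|\le1/2$ or $R/2\le|x|\le2R/3$. All conformal factors lie between $R^{-C}$ and $R^C$. Since $\sup_{B_R}|U|\le CKR^d$, Caccioppoli's inequality gives
$$\int_{B_{1/2}}|\nabla\psi|^2\le R^C\int_{B_1}\psi^2,\qquad\int_{B_{2R/3}}|\nabla\psi|^2\le R^C\int_{B_R}\psi^2 .$$

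Let $\varphi_-$ be the infimum of $\varphi$ over the part of $\Omega$ where $|X|\le R/10$. Everywhere on $\Omega$ we have $2(\varphi-\varphi_-)\le5k\ell$. Where $|X|\ge R/2$, we have $\varphi-\varphi_-\le-kR\log5+kR/50\le-kR$. Therefore
$$\int_{1/2\le|x|\le R/10}\psi^2\le R^{C}e^{5k\ell}\int_{B_1}\psi^2+R^Ce^{-2kR}\int_{B_R}\psi^2 .$$
In both cases $k\ell\le R^{d-\gamma/3}\log(4R)$. Adding $\int_{B_{1/2}}\psi^2$ proves the proposition with $\sigma=\gamma/4$. ∎

## 5. Proof of the theorem

Constants now depend on $d,\lambda,u,J$. Let $R_1$ be a large integer, fixed below. By the min-max principle,
$$\operatorname{Tr}\mathbf 1_J(H_L)\le CL^d\big(1+\omega((-r,L+r)^d)\big)^{d/2}.\tag{10}$$
So (1) holds for $1\le L<4R_1$ after enlarging $C$, and we assume $L\ge4R_1$.

**Step 1: active blocks.** Tile $\mathbb R^d$ by blocks $\square_b=b+\square$, with $b$ in a cubic lattice. Call $b$ *active* if $\square_b\subset\Lambda$ and $\square_b$ contains exactly $N$ points of $\omega$, one in each $b+O_j$. Blocks inside $\Lambda$ are active independently, each with probability $\lambda^N|\mathcal O|e^{-\lambda|\square|}>0$. Put
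$$F_{b,\eta}(\omega)=\operatorname{Tr}\big[(\mathbf 1_{B(b,1)}-\eta\mathbf 1_{B(b,\rho_*)})\mathbf 1_I(H_L)\big].$$
This is integrable by (10).

Let $\square_b\subset\Lambda$ and $\mathcal A=\{b\text{ active}\}\cap\mathcal B$, where $\mathcal B$ depends only on the points outside $\square_b$. The Mecke formula (formula (6) of [B]), applied $N$ times, gives
$$\mathbb E[\mathbf 1_{\mathcal A}F_{b,\eta}]=\lambda^N\,\mathbb E\Big[\mathbf 1_{\mathcal B}\mathbf 1_{\{\omega(\square_b)=0\}}\int_{\mathcal O}F_{b,\eta}\Big(\omega+\sum_j\delta_{b+x_j}\Big)d\mathbf x\Big].$$
By Proposition 3,
$$\mathbb E[\mathbf 1_{\mathcal A}F_{b,\eta}]\le C\eta^{-2}|I|\,\mathbb P(\mathcal A).\tag{11}$$

**Step 2: good scales.** Let $\mathcal Z$ be the set of centres of blocks meeting $\Lambda$. For an integer $R\in[R_1,L/4]$, call $a\in\mathcal Z$ *$R$-good* if

* there is an active $b$ with $|b-a|\le R/20$, and
* the blocks $\square_{a'}$ with $|a'-a|\le3R$ together contain at most twice their expected number of points.

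For $R_1$ large, at least $cR^d$ blocks are candidates in the first condition. Independence and the Poisson tail bound give
$$\mathbb P(a\text{ is not }R\text{-good})\le2e^{-cR^d}.\tag{12}$$

Let $\mathcal E$ be the event that every $a\in\mathcal Z$ is $\lfloor L/4\rfloor$-good. By (10), (12), a union bound and Cauchy–Schwarz,
$$\mathbb E[\mathbf 1_{\mathcal E^c}\operatorname{Tr}\mathbf 1_I(H_L)]\le Ce^{-cL^d}.\tag{13}$$
On $\mathcal E$, let $R(a)$ be the smallest good scale of $a$. Let $b(a)$ be the lexicographically first active centre within distance $R(a)/20$ of $a$.

**Step 3: every eigenfunction feels the clusters.** Work on $\mathcal E$, and let $\psi$ be a normalized eigenfunction with eigenvalue $E\in J$. Extend it to $\mathbb R^d$ by odd (Dirichlet) or even (Neumann) reflections. Then $\Delta\psi=U\psi$ with $U=V_\omega\circ\pi-E$, where $\pi:\mathbb R^d\to\overline\Lambda$ is the 1-Lipschitz folding map. In particular $U$ is Lipschitz, and
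$$U^*(x)\le C+C\,\omega\big(B(\pi x,1+r)\big).$$

Fix $a\in\mathcal Z$, and write $R=R(a)$, $b=b(a)$. On $B(b,2R)$ the map $\pi$ is a piecewise isometry, at most $3^d$-to-one, with values in $B(b,2R)$. The second condition of goodness thus gives $\int_{B(b,2R)}U^*\le KR^d$, with $K$ independent of $R_1$.

Take $R_1\ge R_0$ so large that $\square_a\subset B(b,R/10)$ and $R\ge\rho_*$. Put $\eta_R=\exp(-R-R^{d-\sigma})$. Proposition 4, centred at $b$, gives
$$\int_{\square_a\cap\Lambda}\psi^2\le e^{R^{d-\sigma}}\Big(\int_{B(b,1)}\psi^2-\eta_R\int_{B(b,\rho_*)}\psi^2\Big)+2e^{-R}\int_{B(a,2R)}\psi^2 .\tag{14}$$

For fixed $R\le L/4$, the balls $B(a,2R)$ overlap at most $CR^d$ times. They lie in $(-L,2L)^d$, over which $\int\psi^2=3^d$. The last terms in (14), summed over $a$, are therefore at most $C\sum_{R\ge R_1}R^de^{-R}$. We fix $R_1$ so large that this is at most $1/2$.

Sum (14) over $a$, and then over an orthonormal basis of eigenfunctions with eigenvalues in $I$. On $\mathcal E$ we obtain
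$$\operatorname{Tr}\mathbf 1_I(H_L)\le2\sum_{a\in\mathcal Z}e^{R(a)^{d-\sigma}}F_{b(a),\,\eta_{R(a)}}.\tag{15}$$

**Step 4: taking expectations.** The event $\mathcal E\cap\{R(a)=R,\ b(a)=b\}$ depends only on the numbers of points in the blocks and on which blocks are active. It forces $b$ to be active, and an active block contains exactly $N$ points. So it has the form required in (11).

Apply (11) to each such event and sum over $b$. For $R>R_1$, the equality $R(a)=R$ implies that $a$ is not $(R-1)$-good. Hence (12) and (15) give
$$\mathbb E[\mathbf 1_{\mathcal E}\operatorname{Tr}\mathbf 1_I(H_L)]\le C|I|L^d\Big(1+\sum_{R>R_1}e^{3R^{d-\sigma}+2R-c(R-1)^d}\Big).$$
The series converges because $\sigma>0$ and $d\ge2$. Together with (13), this proves (1).

Finally, divide (1) by $L^d$ and let $L\to\infty$. This gives $\mathcal N(E')-\mathcal N(E)\le C(E'-E)$ for all continuity points $E<E'$ in $J$. These points are dense and $\mathcal N$ is monotone, so $\mathcal N$ is Lipschitz in the interior of $J$. ∎
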